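\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propos}[thm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\centerline{\Large Fluctuations of the anchored Toom interface}
\centerline{\Large and signed-customer queues}

\vskip 8mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract:}
In the Toom interface each positive integer carries a spin $\pm1$. Every spin trades places, at a rate depending on its sign, with the first opposite spin on its right. Derrida, Lebowitz, Speer and Spohn predicted in 1991 that, under the invariant measure, the sum of the first $L$ spins has variance much smaller than $L$, with exponent $1/2$ when the two rates are equal. We prove that for equal rates the variance is $L^{1/2}$ up to powers of $\log L$, and that for unequal rates it is at most $L^{3/4}$ times a power of $\log L$. Each site is regarded as a queue whose customers have a sign. With Poisson arrivals to the first queue, the tandem is a \emph{multi-line process} of the kind introduced by Ferrari and Martin: each line is driven by \emph{dual points} of the previous one, and a product measure is invariant. Its height is estimated with two martingales, one for the points and one for the dual points. The anchored interface is compared with it by conditioning the arrivals. The lower bound comes from the decay of entropy production along the tandem.

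\medskip
\paragraph{\bf AMS-Classification} 60K35 60K25 82C24

\section{The anchored Toom interface}

A configuration is a sequence $\sigma=(\sigma(1),\sigma(2),\dots)$ of \emph{spins} in $\{-1,+1\}$. Fix two positive rates $\lambda_+,\lambda_-$. In the \emph{Toom interface} of Derrida, Lebowitz, Speer and Spohn \cite{DLSS1,DLSS2}, each spin of sign $\e$ is exchanged at rate $\lambda_\e$ with the first spin of sign $-\e$ on its right.

Influence travels only to the right, so the first $L$ spins form a Markov chain. In this chain a spin with no partner in $\{1,\dots,L\}$ is simply flipped. The chain is irreducible, because the spins $1,\dots,L$ can be set one after the other. Call $\mu_L$ its invariant law, and $\mu$ the law on configurations with marginals $\mu_L$. The \emph{magnetization}
\[
M_L=\sigma(1)+\dots+\sigma(L)
\]
represents the interface between the two phases of Toom's automaton at low noise, at distance $L$ from the corner where it is anchored.

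After a change of the time unit we may assume $\lambda_+\lambda_-=1$. Put
\[
\rho_\e=\frac1{1+\lambda_\e},\qquad m=\rho_+-\rho_- .
\]
Then $\rho_++\rho_-=1$ and $\lambda_\e=\rho_{-\e}/\rho_\e$. Let $\nu$ be the product measure under which each spin equals $\e$ with probability $\rho_\e$. The interface is \emph{unbiased} if $\lambda_+=\lambda_-=1$. Constants $c,C$ depend only on the rates and may change from line to line.

\medskip
\paragraph{\bf Fluctuations}
Far from the origin $\mu$ looks locally like $\nu$ \cite{CKD}. Nevertheless $M_L$ was predicted in \cite{DLSS1,DLSS2} to fluctuate much less than a sum of independent spins, with exponent $1/4$ in the unbiased case and $1/3$ in the biased case. Our main result establishes the first of these exponents.

\begin{thm}\label{main}
For the unbiased interface there is $C$ such that, for all large $L$,
\[
L^{1/2}(\log L)^{-C}\le \Var_\mu M_L\le L^{1/2}(\log L)^{C}.
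\]
Moreover $L^{1/4}(\log L)^{-C}\le |M_L|\le L^{1/4}(\log L)^{C}$ with $\mu$-probability tending to one.
\end{thm}

The upper bounds are a case of the next theorem, which covers all rates. Set $\chi=1/4$ for the unbiased interface and $\chi=3/8$ otherwise. Throughout the paper $L$ is large,
\[
p=\lceil\log L\rceil,\qquad \|\cdot\|\hbox{ is the norm of }L^p,
\]
and $X\lesssim Y$ means $X\le Y(\log L)^C$.

\begin{thm}\label{upper}
For all positive rates, $\|M_L-mL\|\lesssim L^{\chi}$ under $\mu$.
\end{thm}

In particular $\Var_\mu M_L=o(L)$ for all rates, that is, the interface is \emph{hyperuniform}. We do not reach the predicted exponent $1/3$ in the biased case. Nor do we identify the power of the logarithm in Theorem \ref{main}.

\medskip
\paragraph{\bf Distance to the product measure}
The lower bounds in Theorem \ref{main} follow from a quantitative form of the convergence to $\nu$. Write $H(\cdot|\cdot)$ for relative entropy and $\nu_n$ for the law of $n$ spins under $\nu$.

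\begin{thm}\label{local}
For the unbiased interface, uniformly in $n\ge1$,
\[
H(\mu_{L+n}\,|\,\mu_L\times\nu_n)\lesssim n\,L^{-1/2}.
\]
\end{thm}

So the $n$ spins that follow site $L$ are nearly independent, of each other and of all earlier spins, as long as $n$ is slightly below $L^{1/2}$. This length is sharp up to logarithms. Indeed, if $L^{1/2}(\log L)^{C'}\le n\le L$ with $C'$ large, then by Theorem \ref{upper} the sum of these spins is $o(\sqrt n)$ in probability.

\medskip
\paragraph{\bf Queues in tandem}
We build the process one site at a time, and call the trajectory of site $x$ the $x$th \emph{line}. Let $\omega^\e_x$, for $x\ge1$ and $\e=\pm$, be independent Poisson processes on the time axis $\R$ with rates $\lambda_\e$. Their elements are the \emph{points}. Let $\alpha_0^+,\alpha_0^-$ be disjoint locally finite sets, independent of the points. They are the \emph{arrivals} to the first line.

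Suppose the arrivals $\alpha_{x-1}^\pm$ to line $x$ are known. The \emph{events} of sign $\e$ of this line are the times in $\alpha^\e_{x-1}\cup\omega^\e_x$. The spin is constant between events, and each event resets it:
\begin{equation}\label{after}
\sigma_t(x)=\e\ \hbox{ if }t\in\alpha^\e_{x-1},\qquad
\sigma_t(x)=-\e\ \hbox{ if }t\in\omega^\e_x .
\end{equation}
Thus the spin that an event leaves tells whether it is an arrival or a point. Sorting the same events by the spin that they find gives the \emph{dual points} of the line, which are of two kinds:
\begin{equation}\label{before}
\begin{split}
\alpha^\e_x&=\{t\in\alpha^\e_{x-1}\cup\omega^\e_x:\ \sigma_{t-}(x)=\e\},\\
\omega^{*\e}_x&=\{t\in\alpha^\e_{x-1}\cup\omega^\e_x:\ \sigma_{t-}(x)=-\e\}.
\end{split}
\end{equation}
Those in $\alpha_x$ are the \emph{departures} from line $x$, and they are the arrivals to line $x+1$.

A point of sign $\e$ that finds the spin $\e$ flips it and releases a customer of sign $\e$. The customer passes instantly through the following lines with spin $\e$. It stops at the first line with spin $-\e$ and flips that spin. This is the Toom rule. Hence for $\alpha_0=\emptyset$ the construction gives the stationary Toom interface, with law $\mu$ at each time. We call it the \emph{anchored process}.

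For any arrivals define a \emph{height} as follows. Let $h_0(0)=0$, let $t\mapsto h_t(0)$ jump by $2\e$ at the times of $\alpha_0^\e$, and set
\[
h_t(x)=h_t(0)-\sigma_t(1)-\dots-\sigma_t(x).
\]
Then $h_t(x)$ jumps by $2\e$ at the times of $\alpha^\e_x$ and is otherwise constant. In the anchored process $h_t(L)=-M_L$.

\medskip
\paragraph{\bf Multi-line process}
When $\alpha_0^+$ and $\alpha_0^-$ are independent Poisson processes of rate one, we call the tandem the \emph{multi-line process}. It satisfies a version of Burke's theorem.

\begin{propos}\label{burke}
In the multi-line process the following hold for all $n\ge1$ and $t\in\R$.

{\rm (a)} The sets $\alpha_n^\e,\omega_1^{*\e},\dots,\omega_n^{*\e}$, $\e=\pm$, are independent Poisson processes. The rate of $\alpha_n^\e$ is one and that of $\omega_x^{*\e}$ is $\lambda_\e$.

{\rm (b)} The spins $\sigma_t(1),\dots,\sigma_t(n)$ are a function of the restriction of these sets to $(t,\infty)$.

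{\rm (c)} The law of $\sigma_t$ is $\nu$.
\end{propos}

Small perturbations of $\nu$ travel at speed $v=2/(\rho_+\rho_-)$. In this direction the height has small fluctuations.

\begin{propos}\label{stat}
In the multi-line process, $\|h_{L/v}(L)+mL\|\lesssim L^\chi$.
\end{propos}

Section \ref{s2} proves Proposition \ref{burke} and uses the dual points to bound time integrals. Section \ref{s3} proves Proposition \ref{stat}. In Section \ref{s4} the anchored and multi-line processes are governed by the same points, and this coupling gives Theorem \ref{upper}. Theorems \ref{local} and \ref{main} are proved in Section \ref{s5}.

\medskip
\paragraph{\bf Earlier work}
The predictions of \cite{DLSS1,DLSS2} rest on simulations and approximate theories. Devillard and Spohn \cite{DS} and Paczuski, Barma, Majumdar and Hwa \cite{PBMH} argued for a logarithmic correction in the unbiased case, where the variance should be of order $L^{1/2}(\log L)^{1/4}$; see also \cite{SBLS}. Barkema, Ferrari, Lebowitz and Spohn \cite{BFLS} conjectured a Tracy--Widom limit in the biased case.

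The closest rigorous work is that of Crawford, Kozma and De Roeck \cite{CKD}. They prove a linear bound on the mixing time, and the convergence to $\nu$ far from the origin. Their left-to-right coupling argument reappears in Section \ref{s4}. Crawford and De Roeck \cite{CD} prove invariance principles for the process on $\Z$ under product measures, whose invariance goes back to \cite{DLSS2}. As far as we know, neither $\Var_\mu M_L=o(L)$ nor a polynomial lower bound had been proved for any rates.

Our starting point is the multi-line process of Ferrari and Martin \cite{FM}. They stack Hammersley processes so that each one is governed by the dual points of its neighbor. Those points are Poisson by a theorem of Cator and Groeneboom \cite{CG1}, so the stack has a product invariant measure and an explicit time reversal. We observe that the Toom interface is itself such a stack, with one spin per line and with its input removed. In \cite{FM} an exact map leads from the multi-line process to the process of interest. Here an inequality takes its place.

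Comparison with a stationary process is the method of \cite{CG2} for the Hammersley process. Forward and backward martingales go back to Lyons and Zheng \cite{LZ}, and were used for Burgers equations by Gubinelli and Jara \cite{GuJ}. The averaging over growing blocks in Section \ref{s3} is a form of the second order Boltzmann--Gibbs principle of Gon\c calves and Jara \cite{GoJ}. The exponents of Proposition \ref{stat} correspond to the upper bounds of Quastel and Valk\'o \cite{QV} on the Laplace transform of the diffusivity of finite range lattice gases. Balancing bulk and boundary entropy production, as we do in Section \ref{s5}, is an idea of Holley and Stroock \cite{HS}.

\section{The multi-line process}\label{s2}

\paragraph{\bf Proof of Proposition \ref{burke}}
The events of sign $\e$ of the first line form a Poisson process of rate $1+\lambda_\e$. Each of them is, independently, an arrival with probability $\rho_\e$. Mark each event with the spin it leaves. By \eqref{after} the mark is $+$ with probability $\rho_+$, whatever the sign of the event. So, given the times and signs of all events, the marks form a doubly infinite i.i.d.\ sequence.

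Moving each mark to the next event therefore preserves the law of the marked process. Comparing \eqref{after} with \eqref{before}, we see that this shift turns $(\alpha_0,\omega_1)$ into $(\alpha_1,\omega_1^*)$. This proves (a) for $n=1$. If (a) holds for $n-1$, then $(\alpha_{n-1},\omega_n)$ has the law of $(\alpha_0,\omega_1)$ and is independent of $\omega_1^*,\dots,\omega_{n-1}^*$. So (a) holds for $n$. We also see that each $\sigma_t(n)$ equals $\e$ with probability $\rho_\e$.

The events of line $n$ are the elements of $\alpha_n$ and $\omega_n^*$. By \eqref{before}, the first of them after time $s$ determines $\sigma_s(n)$. Hence their restriction to $(t,\infty)$ determines line $n$ on $[t,\infty)$. By \eqref{after} it then determines $\alpha_{n-1}$ on $(t,\infty)$. Repeating this for the lines $n-1,\dots,1$ gives (b).

Finally, $\sigma_t(n+1)$ is a function of $\omega_{n+1}$ and of the restriction of $\alpha_n$ to $(-\infty,t]$. By (a) and (b) it is independent of $(\sigma_t(1),\dots,\sigma_t(n))$. This gives (c). \qed

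\medskip
We use Rosenthal's inequality in the following form \cite{H}. For $p\ge2$, the $L^p$ norm of a martingale started at zero is at most $Cp$ times the sum of two $L^p$ norms: that of the square root of its predictable quadratic variation, and that of its largest jump. In particular, for independent centered variables,
\begin{equation}\label{indep}
\Big\|\sum_i X_i\Big\|\le Cp\Big(\sum_i\|X_i\|^2\Big)^{1/2}.
\end{equation}

The inequality passes to Poisson integrals by discretizing time. Let $N_i$ be independent Poisson processes with rates $r_i\le C$. Let $G_i$ be predictable, with $\sum_i\|G_i(t)\|^2\le A^2$ for all $t$. Then for $T\ge1$
\begin{equation}\label{ros}
\Big\|\sum_i\int_0^TG_i(t)\,(N_i(dt)-r_i\,dt)\Big\|\le CpA\sqrt T .
\end{equation}
Indeed, the first of the two norms is at most $CA\sqrt T$ by Minkowski's inequality. The second is at most $(\sum_ir_i\int_0^T\|G_i(t)\|^p\,dt)^{1/p}\le CAT^{1/p}$.

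Let $\sigma^{a,b}$ be $\sigma$ with the spins at $a$ and $b$ exchanged, and write
\[
\nabla_zu(\sigma)=u(\sigma^{z,z+1})-u(\sigma).
\]
The next lemma counts the same jumps twice, once with the points and once with the dual points.

\begin{lemma}\label{grad}
Let $u_z(t,\sigma)$ be finitely many functions, continuous in $t$ and depending on finitely many spins. Assume that $\sum_z\|\nabla_zu_z(t,\cdot)\|^2\le A^2$ under $\nu$ for all $t$. Then in the multi-line process, for $T\ge1$,
\[
\Big\|\int_0^T\sum_z\nabla_zu_z(t,\sigma_t)\,dt\Big\|\le CpA\sqrt T .
\]
\end{lemma}

\paragraph{\bf Proof}
Write $\nabla_zu_z=G_z+G_z^*$, where $G_z$ is supported on $\{\sigma(z)=+,\ \sigma(z+1)=-\}$ and $G_z^*$ on $\{\sigma(z)=-,\ \sigma(z+1)=+\}$. Then $G^*_z(t,\sigma^{z,z+1})=-G_z(t,\sigma)$. By \eqref{after} and \eqref{before}, the following two conditions on a time $t$ are equivalent:
\begin{itemize}
\item $t\in\omega_z^+$, and the spins of $\sigma_{t-}$ at $z,z+1$ are $+,-$;
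\item $t\in\omega_{z+1}^{*+}$, and the spins of $\sigma_t$ at $z,z+1$ are $-,+$.
\end{itemize}
At such a time $\sigma_t=\sigma_{t-}^{z,z+1}$. Therefore
\[
\sum_z\int_0^TG_z(t,\sigma_{t-})\,\omega_z^+(dt)
+\sum_z\int_0^TG^*_z(t,\sigma_t)\,\omega_{z+1}^{*+}(dt)=0 .
\]
Subtracting $\lambda_+dt$ from each counting measure gives
\[
-\lambda_+\int_0^T\sum_z\nabla_zu_z(t,\sigma_t)\,dt=X+X^*,
\]
where $X$ and $X^*$ are the two compensated sums. The integrands of $X$ are predictable. By Proposition \ref{burke}(a,b), $X^*$ is a compensated Poisson integral whose integrands are predictable when time runs backwards. Since $\sigma_t$ has law $\nu$, \eqref{ros} applies to both. \qed

\section{Fluctuations of the multi-line process}\label{s3}

In this section, norms of functions of $\sigma$ are taken under $\nu$. Put $d=3$ in the unbiased case and $d=2$ otherwise, so that $\chi=(5-d)/8$.

Let $R_x^\e\in\{0,\dots,x\}$ be the length of the run of spins $\e$ that ends at $x$. Departures of sign $\e$ from line $x$ have intensity
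\[
r_x^\e=\lambda_\e R_x^\e+\one\{R^\e_x=x\}.
\]
Define
\[
w_x=2(r_x^+-r_x^-)-v(\sigma(x)-m).
\]
By Proposition \ref{burke}, $r_x^\e$ has mean one, so $w_x$ has mean zero. The tails of $w_x$ are exponential, uniformly in $x$.

For $1\le k\le x$, let $W_{x,k}$ be the average of $w_x$ over all permutations of the spins in the block $\{x-k+1,\dots,x\}$. Thus $W_{x,1}=w_x$.

\begin{lemma}\label{block}
Uniformly in $1\le k\le x$ and in the sites $a,b$,
\[
\|W_{x,k}\|\lesssim k^{-d/2},\qquad
\|W_{x,k}(\sigma^{a,b})-W_{x,k}(\sigma)\|\lesssim k^{-(d+1)/2}.
\]
\end{lemma}

\paragraph{\bf Proof}
Suppose the block contains $n$ plus spins, with $0<n<k$. In a uniform rearrangement the final run of plus spins has mean length $n/(k-n+1)$. So $W_{x,k}=f_k(n/k)$, where
\[
f_k(s)=\frac{2\lambda_+s}{1-s+1/k}-\frac{2\lambda_-(1-s)}{s+1/k}-2v(s-\rho_+).
\]
Let $f$ be the same expression without the terms $1/k$. The choice of $\rho_+$ and $v$ gives $f(\rho_+)=f'(\rho_+)=0$. In the unbiased case $f$ and $f_k$ are odd about $1/2$, so that also $f''(1/2)=0$ and $f_k(1/2)=0$.

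Put $\delta=|s-\rho_+|$ and $\delta_0=\frac12\min(\rho_+,\rho_-)$. On the interval $\delta\le\delta_0$, both $f_k-f$ and its derivative are $O(1/k)$. Hence, on this interval,
\[
|f_k(s)|\le C(\delta^d+\delta^{d-2}/k),\qquad |f_k'(s)|\le C(\delta^{d-1}+1/k).
\]
For $s=n/k$, Hoeffding's inequality gives $\|\delta^j\|\lesssim k^{-j/2}$ for $j\le3$. An exchange changes $s$ by at most $1/k$. This proves both bounds on the event that $\delta\le\delta_0$ for both $\sigma$ and $\sigma^{a,b}$.

The complement has probability at most $4e^{-ck}$. By Jensen's inequality the $L^{2p}$ norm of $W_{x,k}$ is at most that of $w_x$, which is at most $Cp$. By the Cauchy--Schwarz inequality the complement contributes at most $Cp\,e^{-ck/p}\le Cp^3k^{-2}$ to either norm. \qed

\begin{lemma}\label{tele}
For $1\le K\le x$ there are functions $u_{x,j}$ of the first $x$ spins such that
\[
w_x=W_{x,K}+\sum_{j=1}^{K-1}\nabla_{x-j}u_{x,j},\qquad
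\|\nabla_{x-j}u_{x,j}\|\lesssim j^{(1-d)/2}.
\]
\end{lemma}

\paragraph{\bf Proof}
Adding the site $x-k$ to the block gives
\begin{equation}\label{step}
W_{x,k+1}(\sigma)-W_{x,k}(\sigma)=\frac1{k+1}\sum_{y=x-k+1}^x
\big[W_{x,k}(\sigma^{x-k,y})-W_{x,k}(\sigma)\big].
\end{equation}
The map $\sigma\mapsto\sigma^{x-k,y}$ is a composition $s_1\circ\dots\circ s_q$ of nearest neighbor exchanges in $\{x-k,\dots,x\}$, in which each bond is used at most twice. With $U_i=W_{x,k}\circ s_1\circ\dots\circ s_{i-1}$, the bracket in \eqref{step} equals
\[
\sum_{i=1}^q[U_i(s_i\sigma)-U_i(\sigma)].
\]
The $i$th term is a gradient across the bond of $s_i$. As $\nu$ is invariant under permutations, this term has the law of $W_{x,k}(\sigma^{a,b})-W_{x,k}(\sigma)$ for some $a,b$.

Now sum \eqref{step} over $1\le k<K$. The bond $(x-j,x-j+1)$ occurs only for $k\ge j$. By Lemma \ref{block} its total contribution has norm $\lesssim\sum_{k\ge j}k^{-(d+1)/2}\lesssim j^{(1-d)/2}$. \qed

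\medskip
\paragraph{\bf Proof of Proposition \ref{stat}}
Set
\[
T=L/v,\qquad K=\lceil L^{1/2}\rceil,\qquad \ell=\lceil L^{2\chi}\rceil\ge K.
\]
Consider a walk that starts uniformly in $\{\ell+1,\dots,2\ell\}$ and steps one unit to the right at rate $v$. Let $\varphi_t$ be its law at time $t$. Then $\varphi_t$ is supported on $x>\ell$, and
\begin{equation}\label{phi}
\sum_x\varphi_t(x)^2\le\max_x\varphi_t(x)\le1/\ell .
\end{equation}
The tail of $\varphi_t$ is superexponential, so the sums below are limits of finite sums, to which our estimates apply uniformly. We follow the averaged height
\[
F_t=\sum_x\varphi_t(x)\,(h_t(x)+mx).
\]

At a fixed time, $h_t(x)+mx$ is a centered random walk in $x$. Also $\sum_x\varphi_T(x)|x-L|\le2\ell+\sqrt L\le3\ell$. By \eqref{indep},
\begin{equation}\label{ends}
\|F_0\|\lesssim\ell^{1/2},\qquad \|F_T-h_T(L)-mL\|\lesssim\ell^{1/2}.
\end{equation}

The motion of $\varphi_t$ gives $F_t$ the drift $-v\sum_x\varphi_t(x)(\sigma_t(x+1)-m)$. The jumps of the height give it the drift $2\sum_x\varphi_t(x)(r_x^+-r_x^-)$. The total is
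\[
\sum_x\varphi_t(x)\,\big[w_x-v(\sigma(x+1)-\sigma(x))\big],
\]
evaluated at $\sigma_t$. By Lemma \ref{tele},
\begin{equation}\label{dec}
F_T-F_0=Y+\int_0^T\sum_z\nabla_zu_z(t,\sigma_t)\,dt
+\int_0^T\sum_x\varphi_t(x)W_{x,K}(\sigma_t)\,dt ,
\end{equation}
where $Y$ is the compensated sum of the jumps of $F$, and
\[
u_z(t,\sigma)=-v\varphi_t(z)\sigma(z)+\sum_{j=1}^{K-1}\varphi_t(z+j)\,u_{z+j,j}(\sigma).
\]
We bound the three terms of \eqref{dec} in turn.

1) A point of $\omega_y^\e$ at time $t$ changes $F$ by
\[
2\e\sum_{x\ge y}\varphi_t(x)\,\one\{\sigma_{t-}(y)=\dots=\sigma_{t-}(x)=\e\}.
\]
An arrival in $\alpha_0^\e$ changes it by the same expression with $y=1$. The norm of this jump is at most $2\sum_{x\ge y}\varphi_t(x)\rho_\e^{(x-y+1)/p}$. By Young's convolution inequality and \eqref{phi}, the squares of these norms add up to at most $Cp^2/\ell$. So \eqref{ros} gives $\|Y\|\lesssim(L/\ell)^{1/2}$.

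2) Young's inequality and Lemma \ref{tele} give
\[
\Big(\sum_z\|\nabla_zu_z(t,\cdot)\|^2\Big)^{1/2}
\lesssim\ell^{-1/2}\Big(1+\sum_{1\le j<K}j^{(1-d)/2}\Big)\lesssim\ell^{-1/2}K^{(3-d)/2}.
\]
By Lemma \ref{grad} the second term has norm $\lesssim(L/\ell)^{1/2}K^{(3-d)/2}$.

3) The function $W_{x,K}$ depends on spins outside its block only when the block is constant. Replace it by its conditional expectation given the spins of the block. As at the end of the proof of Lemma \ref{block}, the error has norm at most $Cp\,e^{-cK/p}\le L^{-2}$. The new variables are centered, and they are independent when $x$ runs over a residue class modulo $K$. Apply \eqref{indep} within each class, and the Cauchy--Schwarz inequality to the sum over the classes. This gives
\[
\Big\|\sum_x\varphi_t(x)W_{x,K}\Big\|\lesssim K^{1/2}\ell^{-1/2}K^{-d/2}.
\]
So the third term has norm $\lesssim L\,\ell^{-1/2}K^{(1-d)/2}$.

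Each of the three bounds is $\lesssim L^{(5-d)/4}\ell^{-1/2}\le L^\chi$. Together with \eqref{ends} this proves the proposition. \qed

\section{Multi-line and anchored processes}\label{s4}

\paragraph{\bf Proof of Theorem \ref{upper}}
Let $h$ be the height of the multi-line process and $g$ that of the anchored process, both governed by the same points $\omega$. At a time $t\in\omega_x^\e$ we have
\[
h_t(x)=h_t(x-1)+\e .
\]
At any other time $h_t(x)$ is the median of the three numbers
\[
h_{t-}(x),\qquad h_t(x-1)-1,\qquad h_t(x-1)+1 .
\]
The same rules hold for $g$. Both rules are monotone, and the first does not involve the previous height at $x$. So if $g(x-1)\le h(x-1)$ throughout a time interval, then $g(x)\le h(x)$ from the first point of $\omega_x$ in that interval until its end.

Let $T=L/v$. Since $v\ge8$, the interval $I=[T-L,T]$ contains $0$. Define two events:
\begin{align*}
E&=\{h_t(0)\ge0\hbox{ for all }t\in I\},\\
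E'&=\{\hbox{there are }t_1<\dots<t_L\hbox{ in }I\hbox{ with }t_x\in\omega_x^+\cup\omega_x^-\hbox{ for each }x\}.
\end{align*}
As $g_t(0)=0$ for all $t$, induction on $x$ gives $g_T(L)\le h_T(L)$ on $E\cap E'$. Hence
\begin{equation}\label{cmp}
\one_E\,\one_{E'}\,(g_T(L)+mL)^+\le|h_T(L)+mL| .
\end{equation}

Read forwards and backwards from time $0$, $h_t(0)$ gives two independent symmetric random walks with steps $\pm2$. Each stays nonnegative for a time $L$ with probability at least $cL^{-1/2}$. So $\PP(E)\ge c/L$, and our choice of $p$ gives $\PP(E)^{-1/p}\le C$. Also $\PP(E')\ge1-e^{-cL}$, because $\lambda_++\lambda_-\ge2$.

The event $E$ depends only on $\alpha_0$, while $g$ and $E'$ depend only on $\omega$. Moreover $|g_T(L)+mL|\le2L$. Therefore \eqref{cmp} and Proposition \ref{stat} give
\[
\|(g_T(L)+mL)^+\|\le\PP(E)^{-1/p}\,\|h_T(L)+mL\|+2Le^{-cL/p}\lesssim L^\chi .
\]
The negative part is bounded in the same way, using the event that $h_t(0)\le0$ on $I$. Finally, $-g_T(L)$ has the law of $M_L$ under $\mu$. \qed

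\section{Entropy production and the lower bound}\label{s5}

In this section the interface is unbiased, and all expectations and norms refer to $\mu$.

In the chain on $n$ spins each site acts at rate one. A \emph{move} is a pair $(\sigma,x)$, and $T_x\sigma$ denotes its result. Let $R_n$ be the length of the constant run that ends at $n$. If $x\le n-R_n$ the move is an \emph{exchange}. Otherwise it is a \emph{departure} from line $n$, and it flips the spin at $x$. Stationarity reads
\begin{equation}\label{bal}
n\,\mu_n(\sigma')=\sum_{(\sigma,x):\,T_x\sigma=\sigma'}\mu_n(\sigma).
\end{equation}
In particular $\mu_n(\sigma)\le n\,\mu_n(T_x\sigma)$.

For $a,b>0$ let $\Phi(a,b)=a\log(a/b)-a+b$. This function is subadditive, by the log-sum inequality, and it satisfies
\begin{equation}\label{Phi}
(\sqrt a-\sqrt b)^2\le\Phi(a,b)\le C\big(1+\log^+(a/b)\big)(\sqrt a-\sqrt b)^2 .
\end{equation}
The \emph{entropy production} of a move is $\Phi(\mu_n(\sigma),\mu_n(T_x\sigma))$. Let $B_n$ be the total production of the departures. For $z<N$ put
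\[
D_N(z)=\sum_\sigma\Big(\sqrt{\mu_N(\sigma)}-\sqrt{\mu_N(\sigma^{z,z+1})}\Big)^2 .
\]
The production of the departures from one line controls that of all later lines.

\begin{lemma}\label{mono}
For $2\le n\le N$,
\[
B_N+\sum_{z=n}^{N-1}D_N(z)\le B_n+\frac1n .
\]
\end{lemma}

\paragraph{\bf Proof}
Let $P_n$ be the total production of all moves of the chain on $n$ spins. By stationarity the logarithmic terms add up to zero. So $P_n+n$ is the mean number of moves that lead to a configuration $\sigma'$ with law $\mu_n$.

We count these moves. Let $\iota$ be the length of the constant run that starts at site $1$. An exchange leading to $\sigma'$ is determined by its right site, which can be any site outside the initial run. Its left site is then the last earlier site with the opposite spin. A departure leading to $\sigma'$ acts at the last occurrence in $\sigma'$ of one of the two signs. Hence
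\[
P_n=2-\mu(\iota\ge n)-\mu[\min(\iota,n)],
\]
and so $P_N-P_n\le\mu(\iota\ge n)$. Only one move leads to each constant configuration, and \eqref{bal} gives $n\,\mu(\iota\ge n)=\mu(\iota=n-1)\le1$. Therefore $P_N\le P_n+1/n$.

Now split $P_N$. By subadditivity, applied to the sum over the last $N-n$ spins, the exchanges within $\{1,\dots,n\}$ produce at least $P_n-B_n$. For $n\le z<N$ the exchanges of $z$ with $z+1$ produce at least $D_N(z)$, by \eqref{Phi}. The departures produce $B_N$, and the remaining terms are nonnegative. \qed

\medskip
Let $\cF_y$ be generated by the first $y$ spins, and put
\[
e_y=\mu[\sigma(y)\,|\,\cF_{y-1}],\qquad b_y=\mu[e_y^2].
\]
The move $(\sigma,n)$ is always a departure from line $n$. Keeping only these moves and using \eqref{Phi},
\begin{equation}\label{bB}
B_n\ge\mu\big[(\sqrt{1+e_n}-\sqrt{1-e_n})^2\big]\ge b_n .
\end{equation}
A spin with mean $e$ has relative entropy at most $e^2$ with respect to a fair spin. So the chain rule gives, for $x<n$,
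\begin{equation}\label{chain}
H(\mu_n\,|\,\mu_x\times\nu_{n-x})\le\sum_{y=x+1}^nb_y .
\end{equation}
The next lemma is a converse to \eqref{bB}.

\begin{lemma}\label{conv}
For $1\le J<n$,
\[
B_n\le C\log n\,\Big(J\sum_{y=n-J+1}^nb_y+\sum_{j\ge J}\mu(R_n\ge j)\Big).
\]
\end{lemma}

\paragraph{\bf Proof}
By \eqref{bal} and \eqref{Phi}, the production of a move is at most $C\log n$ times
\[
\big(\sqrt{\mu_n(\sigma)}-\sqrt{\mu_n(T_x\sigma)}\big)^2 .
\]
Let $S_j$ be the sum of these squares over the departures with $x=n-j+1$.

Suppose $j\le J$. The measure $\pi=\mu_{n-j}\times\nu_j$ is invariant under the flip at $x$. Also $\sum_\sigma(\sqrt{\mu_n(\sigma)}-\sqrt{\pi(\sigma)})^2\le H(\mu_n|\pi)$ by \eqref{Phi}. The triangle inequality and \eqref{chain} give $S_j\le4\sum_{y=x}^nb_y$.

Suppose $j>J$. The move starts from a configuration with $R_n\ge j$ and leads, injectively, to one with $R_n=j-1$. Since $(\sqrt a-\sqrt b)^2\le a+b$, we get $S_j\le\mu(R_n\ge j-1)$. \qed

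\medskip
Theorem \ref{upper} now lets us bound $B_{2L}$ in terms of $B_L$.

\begin{lemma}\label{decay}
$B_L\lesssim L^{-1/2}$.
\end{lemma}

\paragraph{\bf Proof}
Write $D(z)=D_{3L}(z)$ and $\Delta=B_L+1/L$. By Lemma \ref{mono}, $\sum_{z=L}^{3L-1}D(z)\le\Delta$. Below, $y$ runs over $L<y\le2L$.

\emph{Conditional means.} Let $G$ be $\cF_{y-1}$-measurable and let $y\le z<3L$. Then $G$ is unchanged by the exchange of $z$ and $z+1$. By the Cauchy--Schwarz inequality,
\[
\mu[G\,(\sigma(z)-\sigma(z+1))]
\le\sum_\sigma|G(\sigma)|\,\big|\mu_{3L}(\sigma)-\mu_{3L}(\sigma^{z,z+1})\big|
\le2\big(D(z)\,\mu[G^2]\big)^{1/2}.
\]
So the conditional mean of $\sigma(z)-\sigma(z+1)$ given $\cF_{y-1}$ has $L^2$ norm at most $2D(z)^{1/2}$.

For $1\le k\le L$ let
\[
a_{y,k}=k^{-1}\mu[M_{y+k-1}-M_{y-1}\,|\,\cF_{y-1}].
\]
Telescoping gives $\mu[(e_y-a_{y,k})^2]\le4k\sum_{z=y}^{y+k-2}D(z)$. Summing over $y$, and applying Theorem \ref{upper} to the two magnetizations, we obtain
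\begin{equation}\label{two}
\sum_y\mu[(e_y-a_{y,k})^2]\le4k^2\Delta,\qquad \|a_{y,k}\|\lesssim L^{1/4}/k .
\end{equation}
In particular
\begin{equation}\label{sumb}
\sum_yb_y\lesssim k^2\Delta+L^{3/2}/k^2 .
\end{equation}

\emph{Long runs.} Put $J=\lceil20\log L\rceil$ and $q=\lceil L^{3/10}\rceil$, and let $3L/2<n\le2L$. By Markov's inequality with exponent $p$, \eqref{two} and Theorem \ref{upper} imply
\[
\mu(|a_{y,q}|>1/4)\le L^{-5},\qquad
\mu(R_n\ge q)=\mu(|M_n-M_{n-q}|=q)\le L^{-5}.
\]
The first part of \eqref{two}, with $k=q$, then gives
\begin{equation}\label{bad}
\sum_y\mu(|e_y|>1/2)\le64q^2\Delta+L^{-4}.
\end{equation}
When $|e_y|\le1/2$, each value of $\sigma(y)$ has conditional probability at most $3/4$. Hence
\[
\mu(R_n\ge J)\le2(3/4)^J+\sum_{y=n-J+1}^n\mu(|e_y|>1/2).
\]
Since $(3/4)^J\le L^{-5}$, it follows that
\begin{equation}\label{runs}
\begin{split}
\sum_{j\ge J}\mu(R_n\ge j)&\le q\,\mu(R_n\ge J)+2L\,\mu(R_n\ge q)\\
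&\le q\sum_{y=n-J+1}^n\mu(|e_y|>1/2)+CL^{-4}.
\end{split}
\end{equation}

\emph{The recursion.} By Lemma \ref{mono}, $B_{2L}\le B_n+1/L$ for $3L/2<n\le2L$. Average the bound of Lemma \ref{conv} over these $n$, and insert \eqref{sumb}, \eqref{bad} and \eqref{runs}. We find, uniformly in $1\le k\le L$,
\[
B_{2L}\lesssim\frac{k^2+q^3}{L}\Big(B_L+\frac1L\Big)+\frac{L^{1/2}}{k^2}+\frac1L .
\]
Here $q^3/L=O(L^{-1/10})$. Take $k=\lceil L^{1/2}(\log L)^{-A}\rceil$ with $A$ large and fixed. Then for all large $L$
\[
B_{2L}\le\tfrac12B_L+L^{-1/2}(\log L)^C .
\]
So the numbers $\beta_i=2^{i/2}B_{2^i}$ satisfy $\beta_{i+1}\le2^{-1/2}\beta_i+Ci^C$ for large $i$, and they grow at most polynomially in $i$. This proves the lemma for powers of two. Lemma \ref{mono} extends it to all $L$. \qed

\medskip
\paragraph{\bf Proof of Theorem \ref{local}}
By \eqref{bB} and Lemmas \ref{mono} and \ref{decay}, every $y>L$ satisfies
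\[
b_y\le B_y\le B_L+1/L\lesssim L^{-1/2}.
\]
Insert this in \eqref{chain}. \qed

\medskip
\paragraph{\bf Proof of Theorem \ref{main}}
The upper bounds follow from Theorem \ref{upper} and Markov's inequality.

For the lower bounds take $n=\lfloor L^{1/2}(\log L)^{-A}\rfloor$. If $A$ is large, Theorem \ref{local} shows that $H(\mu_L\,|\,\mu_{L-n}\times\nu_n)\to0$. By Pinsker's inequality, the total variation distance between these two measures also tends to zero.

Under $\mu_{L-n}\times\nu_n$, the variable $M_L$ is $M_{L-n}$ plus an independent simple random walk of $n$ steps. It therefore takes any given value with probability at most $Cn^{-1/2}$. Consequently
\[
\mu\big(|M_L|\le\sqrt n/\log L\big)\to0 ,
\]
which is the lower bound on $|M_L|$. By the symmetry between the two signs, $M_L$ has mean zero. So $\Var_\mu M_L\ge n/(2\log^2L)$ for large $L$. \qed

\end{document}
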